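\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection.\alph{subsection}}
\newtheorem{mtheorem}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem*{remark*}{Remark}
\def\CC{\mathbb{C}}\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}\def\PP{\mathbb{P}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}\def\cO{\mathcal{O}}\def\cW{\mathcal{W}}
\def\bu{\boldsymbol{u}}\def\bv{\boldsymbol{v}}\def\Db{D^b}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Pic}{Pic}

\title[Frobenius structures and noncommutative deformations]{Frobenius structures and noncommutative deformations of surfaces}
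\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Frobenius structure on quantum cohomology is not invariant under noncommutative deformations of the derived category, and that even its semisimplicity is not. After blowing up enough points, Dolgachev surfaces of every type and the Lee--Park surfaces of general type have derived categories which are deformation equivalent, through smooth and proper dg categories, to those of rational surfaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
This article asks how far the Frobenius structure on quantum cohomology belongs to the derived category. Its starting point is \cite{DS}, where A.~Douai and C.~Sabbah compute the canonical Frobenius structure of the function $\sum_iw_iu_i$ on the torus $\prod_iu_i^{w_i}=1$. That structure is semisimple and is fixed by a few discrete data. It was later identified with the quantum cohomology of the weighted projective space $\PP(w)$ \cite{CCLT}.

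Dubrovin's conjecture \cite{Du} (see \cite{Ba} for varieties which are not Fano) gives such data a categorical meaning. The quantum cohomology of a smooth projective variety $S$ should be generically semisimple exactly when $\Db(S)$ has a full exceptional collection, and the Stokes matrix should be the Gram matrix of such a collection. More generally, a smooth and proper dg category is expected to have a Frobenius manifold as its K\"ahler moduli space (cf.\ \cite{Br} and the introduction of \cite{NST}).

Gromov--Witten invariants do not change under deformation, and neither do Gram matrices. It is therefore natural to look for a construction of the Frobenius structure which is invariant under deformations of the category. We will show that there is none.

\subsection{}
We work over $\CC$. Derived categories carry their standard dg enhancements. In a semiorthogonal decomposition $\langle\cA,\cB\rangle$ there are no morphisms from $\cB$ to $\cA$, so that $\cB={}^\perp\!\cA$.

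Let $B=\operatorname{Spec}R$ be a smooth connected affine curve. A \emph{family} over $B$ is a category $\cA=\Perf(A)$, where $A$ is a smooth and proper dg $R$-algebra. This means that $A$ is perfect over $R$ and over $A\otimes_RA^{\mathrm{op}}$ \cite{TV}. The fibres of the family are the categories $\cA_b=\Perf(A\otimes_R\CC(b))$. \emph{Deformation equivalence}, denoted by $\sim$, is the equivalence relation on smooth and proper dg categories generated by being fibres of one family.

If $S$ is a smooth projective surface, $\Bl_kS$ denotes its blow-up at $k$ distinct points. The class of $\Db(\Bl_kS)$ does not depend on the points.

\subsection{}
A \emph{Wahl singularity} is a cyclic quotient singularity $\frac1{n^2}(1,na-1)$, with $0<a<n$ coprime. Let $W$ be a projective surface with such singularities. A smooth surface $X$ is a \emph{$\QQ$-Gorenstein smoothing} of $W$ if it is a fibre of a flat projective morphism $\cW\to B$ which has $W$ as its fibre at a point $o$, is smooth over $B\smallsetminus\{o\}$, and has $K_\cW$ $\QQ$-Cartier. As a $4$-manifold, $X$ is obtained from the minimal resolution of $W$ by rational blow-down. We will prove that, up to blow-ups, this surgery is a noncommutative deformation.

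\begin{mtheorem}\label{th:wahl}
Let $X$ be a $\QQ$-Gorenstein smoothing of a surface $W$ with Wahl singularities, such that $p_g(X)=0$ and $H_1(X,\ZZ)=0$. Assume that $W$ has only one singular point, or that $H^2(W,T_W)=0$. Let $Y$ be the minimal resolution of $W$ and $s$ the number of its exceptional curves. Then, for all large $k$,
\[
\Db(\Bl_{k+s}X)\sim\Db(\Bl_kY).
\]
\end{mtheorem}

\subsection{}
The surface $Y$ can be rational when $X$ is not. This happens for Dolgachev surfaces with arbitrary coprime multiplicities \cite[\S4]{U}. It also happens for the simply connected minimal surfaces of general type with $p_g=0$ and $K^2=2,3,4$ of Lee--Park and Park--Park--Shin \cite{LP,PPS}. Our main result follows.

\begin{mtheorem}\label{th:main}
Let $X$ be one of these surfaces, let $k$ be large, and put
\[
S=\Bl_kX,\qquad S'=\Bl_{k+9-K_X^2}\PP^2.
\]
Then $\Db(S)\sim\Db(S')$. The big quantum cohomology of $S'$ is generically semisimple, and that of $S$ is semisimple at no point.

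Hence no invariant of smooth and proper dg categories which is constant in families can determine the Frobenius structure on quantum cohomology, or decide whether it is generically semisimple.
\end{mtheorem}

The surfaces $S$ and $S'$ are homeomorphic but not diffeomorphic \cite{FQ}. So neither the smooth structure nor the Kodaira dimension is invariant under noncommutative deformation.

\subsection{}
The proof starts from the semiorthogonal decomposition of a Wahl degeneration, which is due to Karmazyn--Kuznetsov--Shinder \cite{KKS}, Kawamata \cite{Ka} and Tevelev--Urz\'ua \cite{TU}, building on Hacking \cite{H}. It relates the orthogonal of one exceptional object on $X$ to the orthogonal of $s+1$ exceptional objects on~$Y$. Our contribution is to relate the whole categories. We deform the way in which the exceptional objects are glued, and show that blow-ups remove the numerical obstruction to doing so.

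Smooth and proper limits of the derived categories of degenerating varieties were constructed by Kuznetsov--Shinder \cite{KS}. The closest earlier result we know is that of Alexeev--Kuznetsov \cite{AK}, who obtain such a limit for curves degenerating to two components, after adding one exceptional object. Cho--Lee \cite{CL} used Wahl degenerations to construct exceptional collections on Dolgachev surfaces.

\begin{remark*}
Theorem \ref{th:main} does not disprove Dubrovin's conjecture itself. The category $\Db(S)$ is deformation equivalent to one with a full exceptional collection, but we do not produce such a collection on $S$. We also do not know whether the theorem holds for every simply connected nonrational surface with $p_g=0$.
\end{remark*}

\section{The vectors attached to a Wahl chain}\label{sec:vectors}

On $\ZZ^2$ put $(r,d)\wedge(r',d')=rd'-r'd$, and
\[
p=(0,1),\qquad\lambda_d=(1,d),\qquad\tau(r,d)=(r,d+r).
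\]
Two finite sequences of vectors are \emph{equivalent}, written $\equiv$, if they are related by changes of sign of terms and by the following mutually inverse moves on adjacent terms:
\begin{equation}\label{eq:moves}
(u,v)\longmapsto\big(v-(u\wedge v)u,\;u\big),\qquad
(u,v)\longmapsto\big(v,\;u-(u\wedge v)v\big).
\end{equation}
These are the Picard--Lefschetz moves for vanishing cycles on a torus, as used for del Pezzo surfaces in \cite{AKO}. They commute with $\tau$. Writing $p^k$ for $k$ consecutive terms equal to $p$, we will constantly use the special cases
\begin{equation}\label{eq:basic}
(p,v)\equiv(\tau v,p),\qquad(\lambda_d,\lambda_{d+1})\equiv(\lambda_{d+1},p).
\end{equation}

A \emph{Wahl chain} is the Hirzebruch--Jung continued fraction $b=[b_1,\dots,b_s]$ of a number $n^2/(na-1)$. By \cite[Prop.~3.11]{KSB}, all Wahl chains are obtained from $[4]$, for which $(n,a)=(2,1)$, by the operations
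\begin{equation}\label{eq:ops}
\begin{aligned}
b&\longmapsto[b_1+1,b_2,\dots,b_s,2],&\qquad(n,a)&\longmapsto(n+a,a),\\
b&\longmapsto[2,b_1,\dots,b_{s-1},b_s+1],&(n,a)&\longmapsto(2n-a,n).
\end{aligned}
\end{equation}
Put $d_i=\sum_{j>i}(b_j-2)$, so that $d_s=0$ and $d_0=s+1$. Define
\[
\Lambda(b)=(\lambda_{d_0},\dots,\lambda_{d_s}),\qquad h(b)=(n,a).
\]

\begin{lemma}\label{lem:hurwitz}
For any Wahl chain $b$, any $m\geq2$ and all large $k$, we have
\[
\big(p^k,\Lambda(b),\lambda_m\big)\equiv\big(p^{k+s},h(b),\lambda_m\big).\leqno(E_m)
\]
\end{lemma}

\begin{proof}
For any sequence $\bu$, \eqref{eq:basic} gives
\begin{equation}\label{eq:lower}
(p^{k+1},\bu,\lambda_m)\equiv(p^k,\tau\bu,\lambda_{m+1},p)\equiv\tau(p^k,\bu,\lambda_{m-1},\lambda_m).
\end{equation}
Apply this to $\bu=\Lambda(b)$ and to $\bu=(p^s,h(b))$. It shows that $(E_{m-1})$ for $k$ implies $(E_m)$ for $k+1$. It also shows that $(E_2)$ follows from
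\begin{equation}\label{eq:goal}
\big(p^k,\Lambda(b),\lambda_1,\lambda_2\big)\equiv\big(p^{k+s},h(b),\lambda_1,\lambda_2\big)\qquad(k\gg0).
\end{equation}

We argue by induction on $s$; the inductive step imitates a flip of \cite{HTU}. We allow the empty chain, with $\Lambda=(\lambda_0)$ and $h=(1,0)$, for which the lemma is trivial. Let $j\geq0$ be the number of entries $2$ at the end of $b$. By \eqref{eq:ops}, there are two cases:
\begin{itemize}
\item $b=[j+4,2,\dots,2]$, and then we let $c$ be the empty chain;
\item $b=[j+2,c_1,\dots,c_{s'-1},c_{s'}+1,2,\dots,2]$ for a Wahl chain $c$.
\end{itemize}
In both cases $c$ has length $s'=s-j-1$. If $h(c)=(n',a')$, then $(n,a)=((j+2)n'-a',n')$.

Since $h(b)\wedge\lambda_1=n-a$, the second move \eqref{eq:moves} gives
\begin{equation}\label{eq:right}
\big(h(b),\lambda_1\big)\equiv\big(\lambda_1,(a,2a-n)\big)=\big(\lambda_1,\tau^{-j}h(c)\big).
\end{equation}
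On the other side, $\Lambda(b)$ begins with $\lambda_{s+1}$ and ends with $j+1$ terms $\lambda_0$, and $(\lambda_{d_1},\dots,\lambda_{d_{s'}},\lambda_1)=\tau\Lambda(c)$. By \eqref{eq:basic},
\begin{equation}\label{eq:left}
\big(\Lambda(b),\lambda_1\big)\equiv\big(\lambda_{s+1},\tau\Lambda(c),p^{j+1}\big)
\equiv\big(p^{j+1},\lambda_{s'+1},\tau^{-j}\Lambda(c)\big).
\end{equation}
Put $l=k+j+1$, so that $l+s'=k+s$. The left side of \eqref{eq:goal} is then equivalent to
\begin{align*}
\big(\lambda_{s'+1+l},\,p^l,\,\tau^{-j}\Lambda(c),\,\lambda_2\big)
&\equiv\big(\lambda_{s'+1+l},\,p^{l+s'},\,\tau^{-j}h(c),\,\lambda_2\big)\\
&\equiv\big(p^{k+s},\,\lambda_1,\,\tau^{-j}h(c),\,\lambda_2\big).
\end{align*}
Here the first step is $(E_{j+2})$ for $c$, transformed by $\tau^{-j}$. By \eqref{eq:right}, the last sequence is equivalent to the right side of \eqref{eq:goal}.
\end{proof}

\begin{remark}\label{rem:four}
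If $c$ is empty, \eqref{eq:right} and \eqref{eq:left} give $(E_1)$ with $k=0$, hence $(E_m)$ with $k=m-1$. This applies to $b=[4]$, the singularity of $\PP(1,1,4)$. The term $\lambda_m$ cannot be omitted there: in any sequence equivalent to $(p^{k+1},(2,1))$, all first coordinates are even.
\end{remark}

\section{Extensions by exceptional objects}\label{sec:ext}

Let $\cA$ be a family over $\operatorname{Spec}R$, or a smooth and proper category over $R=\CC$. For $t\in\cA$, denote by $t\triangleright\cA=\langle e,\cA\rangle$ the glued category defined by
\[
\RHom(e,e)=R,\qquad\RHom(e,F)=\RHom(t,F)\quad(F\in\cA).
\]
It is smooth and proper over $R$ \cite[Th.~3.24]{LS}, and its fibres are the $t_b\triangleright\cA_b$. Every $R$-linear dg functor $\cA\to\Perf(R)$ has the form $\RHom(t,-)$ \cite[Lemma~2.8]{TV}. So every proper category $\langle e,\cA\rangle$ with $e$ exceptional arises in this way.

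Let $S$ be a smooth projective surface. For $F\in\Db(S)$ put
\[
\nu(F)=\big(\operatorname{rk}F,\,-K_S\cdot c_1(F)\big)\in\ZZ^2.
\]
This vector is unchanged by pull-back to a blow-up. The Riemann--Roch formula gives
\begin{equation}\label{eq:RR}
\chi(F,G)-\chi(G,F)=\nu(F)\wedge\nu(G).
\end{equation}

Let $\cK\subset\Db(S)$ be an admissible subcategory and $\bv=(v_1,\dots,v_r)$ a sequence in $\ZZ^2$. An \emph{extension of $\cK$ of type $\bv$} is a smooth and proper category $\cC=\langle e_1,\dots,e_r,\cK\rangle$, with the $e_i$ exceptional, such that
\[
\chi(e_i,e_j)=v_i\wedge v_j\quad(i<j),\qquad\chi(e_i,F)=v_i\wedge\nu(F)\quad(F\in\cK).
\]

For instance, suppose that $\Db(S)=\langle e_1,\dots,e_r,\cK\rangle$. Orlov's blow-up formula adds on the left an object $\cO_E(-1)$ for each exceptional curve $E$, and $\nu(\cO_E(-1))=p$. Hence, by \eqref{eq:RR},
\begin{equation}\label{eq:blowup}
\Db(\Bl_kS)\text{ is an extension of $\cK$ of type }\big(p^k,\nu(e_1),\dots,\nu(e_r)\big).
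\end{equation}

\begin{proposition}\label{prop:ext}
Assume that $H_1(S,\ZZ)=0$. Two extensions of $\cK$ with equivalent types are deformation equivalent.
\end{proposition}

For objects of a smooth and proper category $\cA$, let $\approx$ be the equivalence relation generated by being fibres of one object of $\cA\otimes\cO(T)$, where $T$ is a smooth connected affine curve.

\begin{lemma}\label{lem:objects}
\begin{enumerate}
\item If $[t]=[t']$ in $K_0(\cA)$, then $t\approx t'$.
\item If $H_1(S,\ZZ)=0$ and $t,t'\in\cK$ satisfy $\chi(t,F)=\chi(t',F)$ for all $F\in\cK$, then $t\approx t'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider a triangle $F'\to F\to F''\xrightarrow{\delta}F'[1]$. The cone of $z\delta$, for $z\in\mathbb{A}^1$, shows that $F\approx F'\oplus F''$. In particular $F\oplus F[1]\approx0$. So the classes for $\approx$ form a group under $\oplus$, and the class map factors through $K_0(\cA)$.

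(2) Put $x=[t]-[t']$. The function $\chi(x,-)$ vanishes on $\cK$ and on $\cK^\perp$, so $x$ is numerically trivial on $S$. Since $H_1(S,\ZZ)=0$, a numerically trivial line bundle is trivial. Thus $x$ has rank zero and trivial determinant, and it is a sum of classes $[\cO_y]-[\cO_z]$ with $y,z\in S$. The projections of $\cO_y$ and $\cO_z$ to $\cK$ are equivalent for $\approx$, as one sees by moving the point along a curve. We conclude by (1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
Let $\cC$ be an extension of type $\bv$. Extend $\nu$ to $K_0(\cC)$ by $\nu(e_i)=v_i$. Then \eqref{eq:RR} holds on $K_0(\cC)$. Shifts and mutations of the $e_i$ therefore change the type by signs and by the moves \eqref{eq:moves}. It remains to compare two extensions of the same type.

Put $\cC_i=\langle e_i,\dots,e_r,\cK\rangle=t_i\triangleright\cC_{i+1}$, and write
\[
[t_i]=[F_i]+\sum_{j>i}m_{ij}[e_j]\quad\text{in }K_0(\cC_{i+1}),\qquad F_i\in\cK.
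\]
The conditions on $\chi(e_i,e_j)$ form a unitriangular system for the integers $m_{ij}$, which thus depend only on $\bv$. The conditions on $\chi(e_i,F)$ then read
\begin{equation}\label{eq:split}
\chi(F_i,F)=w_i\wedge\nu(F)\quad(F\in\cK),\qquad\text{where }w_i=v_i-\sum_{j>i}m_{ij}v_j.
\end{equation}
Say that $t_i$ is \emph{split} if
\begin{equation}\label{eq:ti}
t_i=F_i\oplus\bigoplus_{j>i}e_j^{\oplus m_{ij}},
\end{equation}
where a negative multiplicity stands for copies of $e_j[1]$.

Suppose that $t_1,\dots,t_{i-1}$ are split. A deformation of $t_i$ in $\cC_{i+1}$ over a curve gives a family having $\cC_i$ as a fibre. The objects $e_j$ and the objects of $\cK$ are defined over the whole curve. So the formulas \eqref{eq:ti} for $t_{i-1},\dots,t_1$ make sense in turn, and give a family having $\cC$ as a fibre. By Lemma \ref{lem:objects}(1), we can make $t_i$ split in this way.

By induction, we may assume that all the $t_i$ are split. The category is then determined by $\bv$ and by the $F_i$. By \eqref{eq:split} and Lemma \ref{lem:objects}(2), each $F_i$ is determined up to $\approx$. Deforming the $F_i$ one at a time in \eqref{eq:ti} ends the proof.
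\end{proof}

\section{The limit category}\label{sec:limit}

In this section we prove Theorem \ref{th:wahl} when $W$ has one singular point. Let $\sigma:Y\to W$ be the minimal resolution. Its exceptional curves form a chain $C_1,\dots,C_s$ with $C_i^2=-b_i$, where $b=[b_1,\dots,b_s]$ is the Wahl chain of $(n,a)$. The coefficient of $C_s$ in $\sigma^*K_W-K_Y$ is $a/n$.

We consider line bundles $M$ on $Y$ such that
\begin{equation}\label{eq:M}
M\cdot C_s=-1,\qquad M\cdot C_i=0\quad(i<s).
\end{equation}
Near the chain, $M$ is the ideal of the strict transform of a toric boundary curve of $W$. That curve is smooth, so $R^1\sigma_*M=0$.

The following lemma will be proved in \S\ref{sub:topology}.

\begin{lemma}\label{lem:M}
We have $H_1(Y,\ZZ)=0$ and $H^i(\cO_Y)=H^i(\cO_W)=0$ for $i>0$. Moreover, after an \'etale base change and the blow-up of a positive number of disjoint sections of $\cW\to B$ missing the singular point, there is a line bundle $M$ satisfying \eqref{eq:M} and
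\[
H^\bullet(Y,M)=0,\qquad m:=K_Y\cdot M\geq2.
\]
\end{lemma}

This operation blows up $X$ and $Y$ at the same number of points, so we may assume that it has been performed. Let $\cE\subset\cW$ be one of the exceptional divisors. We will freely replace $B$ by an affine \'etale neighbourhood of $o$, and $X$ by another smooth fibre.

We now recall the decomposition theorem.

\begin{theorem}[{\cite{KKS}, \cite{Ka}, \cite[Th.~1.12 and 1.16]{TU}}]\label{th:TU}
There is a $B$-linear decomposition $\Db(\cW)=\langle\cA,\cB\rangle$ with $\cB\subset\Perf(\cW)$. It is compatible, under derived restriction, with decompositions
\[
\Db(W)=\langle\cA^W,\cB^W\rangle,\qquad\Db(X)=\langle\cA^X,\cB^X\rangle.
\]
The category $\cA^W$ is generated by $\sigma_*M$, and $\cA^X$ by an exceptional bundle $H$ of rank $n$. There is a vector bundle on $\cW$ which restricts on $W$ to an iterated extension of $n^2$ copies of $\sigma_*M$, and on $X$ to $H^{\oplus n}$.
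\end{theorem}

In \cite{TU}, $\sigma_*M$ is the ideal of a curve through the singular point. Any $M$ as in \eqref{eq:M} differs from that case by a line bundle on $W$. This line bundle extends to $\cW$ because $H^2(\cO_W)=0$, and one twists by it.

Since $K_\cW$ is $\QQ$-Cartier, the slope of $H$ can be computed on $W$. It is equal to $-\sigma^*K_W\cdot M=-m+a/n$. Hence
\begin{equation}\label{eq:nuH}
\nu(H)=(n,\,a-nm)=\tau^{-m}h(b).
\end{equation}

On $Y$, put $L_i=M(-C_{i+1}-\dots-C_s)$ for $0\leq i\leq s$. There are exact sequences
\begin{equation}\label{eq:Li}
0\longrightarrow L_{i-1}\longrightarrow L_i\longrightarrow\cO_{C_i}(-1)\longrightarrow0.
\end{equation}
They show that all the $L_i$ are acyclic. The bundles $\cO_Y(-C_i-\dots-C_j)$ are acyclic too. So $(L_0,\dots,L_s,\cO_Y)$ is an exceptional collection. Denote its left orthogonal by~$\cK_Y$. As $K_Y\cdot C_i=b_i-2$, we have
\begin{equation}\label{eq:nuL}
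\big(\nu(L_0),\dots,\nu(L_s)\big)=\tau^{-m}\Lambda(b).
\end{equation}

\begin{lemma}\label{lem:family}
The pair $(H,\cO_X)$ is exceptional. Denote its left orthogonal by $\cK_X$. There is a subcategory $\cK\subset\Perf(\cW)$ which is a family over $B$, whose fibre on $X$ is $\cK_X$, and whose fibre at $o$ is identified with $\cK_Y$ by $\sigma^*$.
\end{lemma}

\begin{proof}
The category $\Db(\cW)$ is smooth over $\CC$ \cite[Th.~6.3]{Lu}, hence so is its component $\cB$ \cite[Th.~3.24]{LS}. Since $\cB$ consists of perfect complexes, it is proper over $B$, and its fibre $\cB_o$ is the thick subcategory of $\Perf(W)$ generated by the restrictions of its objects.

We claim that $\cB_o=\cB^W\cap\Perf(W)$. One inclusion is clear. For the other, $\Perf(W)$ is generated by restrictions of line bundles on $\cW$, and restriction commutes with the projections to $\cB$ and $\cB^W$. In the same way, the fibre of $\cB$ on $X$ is $\cB^X={}^\perp H$.

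The functor $\sigma^*$ identifies $\Perf(W)$ with the left orthogonal of the sheaves $\cO_{C_i}(-1)$ \cite[\S2]{KKS}. By adjunction and \eqref{eq:Li}, it identifies $\cB_o$ with ${}^\perp\langle L_0,\dots,L_s\rangle$. This category is admissible in $\Db(Y)$, hence smooth. By Lemma \ref{lem:smooth} of the Appendix, $\cB$ is a family, once $B$ is shrunk.

Since $M$ is acyclic, $\cO_W\in\cB^W$. The component of $\cO_\cW$ in $\cA$ thus restricts to zero on $W$, and it vanishes once $B$ is shrunk. So $\cO_\cW$ belongs to $\cB$. It is exceptional relative to $B$, and we define $\cK$ by $\cB=\langle\cO_\cW,\cK\rangle$.
\end{proof}

The exceptional objects need not extend across $o$, but their types do.

\begin{proposition}\label{prop:transport}
For any sequence $\bv$, some extension of $\cK_X$ of type $\bv$ is deformation equivalent to some extension of $\cK_Y$ of type $\bv$.
\end{proposition}

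\begin{proof}
Let $G$ be a line bundle on $\cW$. The functor
\[
\cK\longrightarrow\Perf(R),\qquad F\longmapsto\RHom(G,F)\oplus\RHom(F,G)^\vee[1]
\]
has the form $\RHom(t_G,-)$ for some $t_G\in\cK$. Apply \eqref{eq:RR} on $X$, and on $Y$ through $\sigma^*$. On both fibres, the restriction of $t_G$ satisfies
\[
\chi(t_G,F)=\nu(G)\wedge\nu(F)
\]
for every object $F$ of that fibre.

For $G=\cO_\cW$ and $G=\cO_\cW(\cE)$, the vector $\nu(G)$ is $\lambda_0$ and $\lambda_1$ respectively, on both fibres. These vectors generate $\ZZ^2$. Taking sums and shifts, we find objects $F_i\in\cK$ whose restrictions to both fibres satisfy \eqref{eq:split}. Gluing successively along the objects \eqref{eq:ti} gives a family over $B$ with the two required fibres.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:wahl} for one singular point]
By \eqref{eq:blowup}, \eqref{eq:nuH} and \eqref{eq:nuL},
\begin{itemize}
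\item $\Db(\Bl_{k+s}X)$ is an extension of $\cK_X$ of type $\bv=\tau^{-m}(p^{k+s},h(b),\lambda_m)$;
\item $\Db(\Bl_kY)$ is an extension of $\cK_Y$ of type $\bv'=\tau^{-m}(p^k,\Lambda(b),\lambda_m)$.
\end{itemize}
By Proposition \ref{prop:ext} on $X$ and Proposition \ref{prop:transport}, the first category is deformation equivalent to an extension of $\cK_Y$ of type $\bv$. For large $k$ we have $\bv\equiv\bv'$ by Lemma~\ref{lem:hurwitz}. We conclude by Proposition \ref{prop:ext} on $Y$.
\end{proof}

\section{Some geometry of $W$ and end of the proofs}

\subsection{Proof of Lemma \ref{lem:M}}\label{sub:topology}
The space $W$ is obtained from $X$ by collapsing a connected Milnor fibre, and from $Y$ by collapsing a simply connected chain. Hence $H_1(Y,\ZZ)=H_1(W,\ZZ)=0$. The singularity is rational and $\chi(\cO_W)=\chi(\cO_X)=1$. This proves the first assertion, and shows that $\Pic Y=H^2(Y,\ZZ)$. The argument holds for any number of singular points.

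Let $G$ be the first homology group of the smooth locus of $W$. The link of the singular point has $H_1=\ZZ/n^2$, which maps onto the group $H_1=\ZZ/n$ of the Milnor fibre. The Mayer--Vietoris sequences for $W$ and $X$ show that $G$ is a quotient of $\ZZ/n^2$ and that $G/nG=H_1(X,\ZZ)=0$. So $G=0$. But $G$ is the cokernel of the map $\Pic Y\to\ZZ^s$ given by the degrees on the $C_i$. Hence there is a line bundle $M_0$ satisfying \eqref{eq:M}.

Let $N$ be ample on $W$ and put $M_1=M_0\otimes\sigma^*N^{\otimes j}$. As $R^1\sigma_*M_0=0$, we have $H^i(Y,M_1)=0$ for $i>0$ and $j\gg0$. The number $q=h^0(Y,M_1)$ grows quadratically in $j$, while $K_Y\cdot M_1$ is linear in $j$. Take $j$ so large that $q\geq1$ and $K_Y\cdot M_1+q\geq2$.

Choose $q$ general points of $Y$. They impose independent conditions on the sections of $M_1$. After an \'etale base change, they lie on disjoint sections of $\cW\to B$, which we blow up. If $E_1,\dots,E_q$ are the new exceptional curves, then $M=M_1(-\sum E_i)$ is acyclic and satisfies \eqref{eq:M}. Its degree against the canonical class is $K_Y\cdot M_1+q$.\qed

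\subsection{Several singular points}
Assume that $H^2(W,T_W)=0$. Then the versal $\QQ$-Gorenstein deformation of $W$ has a smooth base, which maps smoothly onto the product of the one-dimensional bases of the singular points (cf.\ \cite[\S2]{LP}). As $H^2(\cO_W)=0$, this deformation is projective and algebraizable. Its smooth fibres form a connected family, and $X$ is deformation equivalent to them.

Choose a curve in the base along which one singular point is smoothed and the others deform trivially. Let $W'$ be its general fibre and $Y'$ the minimal resolution of $W'$. By semicontinuity, $H^2(W',T_{W'})=0$. By openness of versality, the $\QQ$-Gorenstein smoothings of $W'$ are deformation equivalent to $X$. In particular $p_g(Y')=0$ and $H_1(Y',\ZZ)=0$, by \S\ref{sub:topology}.

Resolve simultaneously the singular points which deform trivially. This presents $Y'$ as a $\QQ$-Gorenstein smoothing of a surface with one Wahl singularity, whose minimal resolution is $Y$. If $s_1$ is the length of that chain, \S\ref{sec:limit} gives $\Db(\Bl_{k+s_1}Y')\sim\Db(\Bl_kY)$ for all large $k$. Theorem \ref{th:wahl} follows by induction on the number of singular points.\qed

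\subsection{Proof of Theorem \ref{th:main}}
In \cite[\S4]{U} and \cite{LP,PPS}, each surface $X$ is constructed as a $\QQ$-Gorenstein smoothing of a rational surface $W$ with Wahl singularities and $H^2(W,T_W)=0$. It is simply connected, with $p_g=0$ and positive Kodaira dimension. So Theorem \ref{th:wahl} applies with $Y$ rational. A rational surface with $b_2\geq3$ is deformation equivalent to a blow-up of $\PP^2$. As $b_2(X)=10-K_X^2$, we get $\Db(S)\sim\Db(S')$.

The big quantum cohomology of $\PP^2$ blown up at points is generically semisimple, by Bayer's theorem \cite{Ba}. The surface $S$ is not uniruled, so the genus zero stable maps of a given nonzero class miss a general point. Hence every genus zero invariant of nonzero degree with a point insertion vanishes. It follows that $[\mathrm{pt}]\star[\mathrm{pt}]=0$ for all values of the parameters, and the quantum product of $S$ is never semisimple.\qed

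\begin{example}
The number of blow-ups can be small. Let $Z$ be a general Halphen surface of index $3$. It is a blow-up of $\PP^2$ at nine points, with an elliptic fibration having one triple fibre $3\Phi$, where $\Phi\in|{-K_Z}|$, and twelve nodal fibres. Let $Y$ be the blow-up of the node of one of them, $E$ the exceptional curve, and $C$ the strict transform of that fibre. Then $C^2=-4$. Let $W$ be the contraction of $C$.

The dual of $H^2(W,T_W)=H^2(Y,T_Y(-\log C))$ (cf.\ \cite[\S2]{LP}) embeds in $H^0(Z,\Omega^1_Z(2\Phi))$. The sheaf $\Omega^1_Z(2\Phi)$ is an extension of $I(5\Phi)$ by $\cO_Z(-2\Phi)$, where $I$ is the ideal of the twelve nodes. It has no sections, so $W$ has a $\QQ$-Gorenstein smoothing $X$. Let $\Gamma$ be the pull-back of a $(-1)$-curve of $Z$. As $\Gamma\cdot C=3$ is odd, $H_1(X,\ZZ)=0$. As $\sigma^*K_W$ is numerically $\Phi/2$, the surface $X$ is a Dolgachev surface.

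The divisor $D=\Gamma+C+E$ is nef, with $D\cdot C=1$, $D^2=4$ and $K_Y\cdot D=0$. The bundle $M_1=\cO_Y(K_Y+D+C)$ satisfies \eqref{eq:M}, so it has the cohomology of $\cO_Y(K_Y+D)$. By Kawamata--Viehweg vanishing, it can be used in \S\ref{sub:topology}, with $q=3$ and $m=4$. Remark \ref{rem:four} asks for three more points, and we obtain
\[
\Db(\Bl_7X)\sim\Db(\Bl_{16}\PP^2).
\]
\end{example}

\section*{Appendix}
\setcounter{section}{1}\setcounter{equation}{0}
\renewcommand{\thesection}{\Alph{section}}

We prove here the smoothness criterion used in Lemma \ref{lem:family}. A statement of this kind is used in \cite{KS} when the total space is smooth, which $\cW$ is not. All tensor products are derived.

\begin{lemma}\label{lem:smooth}
Let $B=\operatorname{Spec}R$ be a smooth curve and $o\in B$. Let $A$ be a dg $R$-algebra which is perfect over $R$ and smooth over $\CC$. If $A_o=A\otimes_R\CC(o)$ is smooth over $\CC$, then $A$ is smooth over a neighbourhood of $o$.
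\end{lemma}

\begin{proof}
We may assume that $\Omega^1_B$ is trivial. Put $A^e=A\otimes_RA^{\mathrm{op}}$. This algebra is obtained from $A\otimes_\CC A^{\mathrm{op}}$ by restriction to the diagonal of $B\times B$, a Cartier divisor with trivial normal bundle. Hence there is a triangle of $A^e$-modules
\[
A[1]\longrightarrow P_1\longrightarrow A\xrightarrow{\ \theta\ }A[2],
\qquad P_1=A\otimes_{A\otimes_\CC A^{\mathrm{op}}}A^e.
\]
The module $P_1$ is perfect, since $A$ is smooth over $\CC$. Let $P_j$ be the fibre of $\theta^j:A\to A[2j]$. The cone of $P_j\to P_{j+1}$ is $P_1[2j]$, so all the $P_j$ are perfect. If $\theta^j=0$, then $A$ is a direct summand of $P_j$. It therefore suffices to show that some $\theta^j$ vanishes near $o$.

As $A$ has bounded cohomology, it is the homotopy colimit of the $P_j$. The complex $Q=\RHom_{A^e}(P_1,A)$ is perfect over $R$, and the transition maps of the tower $\RHom_{A^e}(P_j,A)$ have fibres $Q[-2j]$. So the tower stabilizes in each degree, and each $\operatorname{Ext}^i_{A^e}(A,A)$ is a finitely generated $R$-module.

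The space $\operatorname{Ext}^i_{A^e}(A,A)/\mathfrak{m}_o$ embeds in the $i$-th cohomology of
\[
\RHom_{A^e}(A,A)\otimes_R\CC(o)=\RHom_{A_o^e}(A_o,A_o).
\]
This complex is bounded, because $A_o$ is smooth and proper. By Nakayama's lemma, $\operatorname{Ext}^{2j}_{A^e}(A,A)$ vanishes near $o$ for large $j$, and so does $\theta^j$.
\end{proof}

\end{document}
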